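\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\free}{\operatorname{free}}
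\newcommand{\exc}{\operatorname{exc}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\clip}{\operatorname{clip}}

\title{Multiplicative error set system sparsification:\\The optimal size at every accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brakensiek, Guruswami and Putterman showed that a weighted set system of chain length $k$ has a $(1\pm\eps)$ sparsifier with $\widetilde O(k/\eps^2)$ atoms, and they conjectured that $O(k/\eps^2)$ atoms suffice. We prove the conjecture, improve on it at both ends of the range of $\eps$, and give matching lower bounds. For all $k\ge1$ and $\eps\le1/2$, the worst-case size is $\Theta(k\,\eps^{-2+2/k})$. If weights may be distorted by a factor $\kappa\ge3$, then $k+O(k\log\kappa/\kappa)$ atoms suffice, and the second term is optimal for $\kappa\le k/9$. At distortion $O(k)$, exactly $k$ atoms suffice. Together these bounds give the order of the best possible error for every chain length and every budget of atoms. The lower bounds already hold for linear codes.
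\end{abstract}

\section{Introduction}

A sparsifier replaces a large weighted object by a small reweighted part of it that answers a prescribed family of queries almost correctly. We consider the case where the queries form an arbitrary set system $\calS\subseteq2^{[m]}$. Given weights $w:[m]\to\R_{\ge0}$ on the atoms, a \emph{$(1\pm\eps)$ sparsifier} is a map $\widetilde w:[m]\to\R_{\ge0}$ with $\widetilde w(S)\in(1\pm\eps)w(S)$ for all $S\in\calS$, where $w(S)=\sum_{x\in S}w(x)$. Its size is $|\supp(\widetilde w)|$. Sparsifiers of graph cuts~\cite{BK96}, of linear codes~\cite{KPS24} and of constraint satisfaction problems (CSPs) are all of this form.

The parameter that controls the size is the \emph{chain length} $\CL(\calS)$ of Bessiere, Carbonnel and Katsirelos~\cite{BCK20}, which is the height of the lattice of unions of members of $\calS$. Brakensiek and Guruswami~\cite{BG25} showed that every set system needs $\CL(\calS)$ atoms for suitable weights, and that $O(\CL(\calS)\log^6m/\eps^2)$ atoms always suffice. Brakensiek, Guruswami and Putterman then proved the following.

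\begin{theorem}[Theorem~1.2 of \cite{BGP26}]\label{thm:BGP}
A weighted set system of chain length $k$ has a $(1\pm\eps)$ sparsifier of size
\[
O\left(\frac{k\log^2(k/\eps)\,(\log\log(k/\eps))^2}{\eps^2}\right).
\]
\end{theorem}

They conjectured that the logarithms can be removed~\cite[Conjecture~5.1]{BGP26}. This has since been proved for binary linear codes by Basu, Kothari, Meka and Tudose~\cite{BKMT26}.

The bound $O(k/\eps^2)$ would leave two questions open. First, the evidence for the factor $1/\eps^2$ comes from graph cuts~\cite{CKST19}, so it applies only when $1/\eps$ is at most polynomial in $k$. What happens for smaller $\eps$? Second, the lower bound that holds for every set system is $k$, with leading constant one. How much accuracy must we give up to get close to $k$ atoms? For the second question it is convenient to say that $\widetilde w$ has \emph{distortion} $\kappa$ if $w(S)\le\widetilde w(S)\le\kappa\,w(S)$ for all $S\in\calS$. Up to scaling, this is a $(1\pm\eps)$ sparsifier with $\kappa=(1+\eps)/(1-\eps)$.

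\subsection{Main Result}

We prove the conjecture and answer both questions. Let $\SP(k,\eps)$ be the least $N$ such that every weighted set system of chain length at most $k$ has a $(1\pm\eps)$ sparsifier of size at most $N$. All implied constants in this paper are absolute.

\begin{theorem}[Main Result]\label{thm:main}
Let $k\ge1$, $\eps\in(0,1)$ and $\kappa=(1+\eps)/(1-\eps)$.
\begin{enumerate}
\item If $\eps\le1/2$, then
\[
\SP(k,\eps)=\Theta\big(k\,\eps^{-2+2/k}\big).
\]
\item If $\eps\ge1/2$, that is, $\kappa\ge3$, then
\[
\SP(k,\eps)\le k+O\left(\frac{k\log\kappa}{\kappa}\right).
\]
If also $\kappa\le k/9$, then $\SP(k,\eps)\ge k+\Omega(k\log\kappa/\kappa)$.
\item There is an absolute constant $C$ such that $\SP(k,\eps)=k$ whenever $\kappa\ge Ck$.
\end{enumerate}
\end{theorem}

Part 1 shows that the conjectured bound is the truth when $\eps\ge2^{-O(k)}$. For smaller $\eps$ the conjectured bound is too large, by the factor $\eps^{-2/k}$. Part 2 shows that once the distortion tends to infinity, however slowly, \emph{every} set system has sparsifiers of size $(1+o(1))\CL(\calS)$. This matches the lower bound of~\cite{BG25} for that same set system, including the leading constant. Solving the three parts for $\kappa$ gives a statement that covers every budget of at least $k$ atoms.

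\begin{corollary}\label{cor:budget}
Let $k\ge2$ and $t\ge0$ be integers. The best distortion that can be guaranteed with $k+t$ atoms, over all weighted set systems of chain length at most $k$, is
\[
\Theta\left(\min\left\{k,\ \frac kt\log\frac{2k}{t}\right\}\right)\quad\text{if }t\le k,
\qquad
1+\Theta\left(\Big(\frac kt\Big)^{\frac{k}{2k-2}}\right)\quad\text{if }t\ge k.
\]
For $t=0$ the minimum is read as $k$.
\end{corollary}

The main new tool is a game based on the contraction operation of~\cite{BGP26}, which drives Part 2. A sparsifier with barely more than $k$ atoms must be almost a basis, in the sense of a triangular sequence (Section~\ref{sec:prelim}). It must also meet every set in many atoms. The first requirement calls for a greedy choice and the second for a random one, and general set systems have no exchange property to reconcile the two. In our game one player picks a block of atoms that all extend the triangular sequence, and the other picks one atom of the block. Against a random opponent, the first player obtains a sequence that is both triangular and well spread.

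Like Theorem~\ref{thm:BGP}, our results are existence statements, and we make no claim about running time.

\subsubsection{Consequences for Codes and Hypergraphs}

The supports of the codewords of a $k$-dimensional linear code form a set system of chain length $k$. So the upper bounds of Theorem~\ref{thm:main} hold for linear codes over every field. Our lower bounds are proved with linear codes: binary ones for Part 2, and codes over fields of size $O(\eps^{-2/k})$ for Part 1. Hence Theorem~\ref{thm:main} also describes code sparsification when the field is arbitrary.

The cuts of a hypergraph on $n$ vertices have chain length at most $n-1$. Thus $n-1+O(n\log\kappa/\kappa)$ hyperedges preserve all cuts up to distortion $\kappa$, whatever the arities. The upper bounds apply in the same way to weighted CSPs, through the translation in~\cite{BG25}.

\subsection{Related Work}

\subsubsection{Linear-size sparsifiers}
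Batson, Spielman and Srivastava~\cite{BSS} gave sparsifiers of size $O(n/\eps^2)$ for graphs. Reis and Rothvoss~\cite{RR26} obtained linear size for $\ell_1$ norms by a volume argument, and~\cite{BKMT26} adapted that argument to abelian Cayley graphs and binary codes. We use the same outer loop as these two papers, namely repeated partial coloring. Our first partial coloring comes from optimizing a random linear objective, an idea of Eldan and Singh~\cite{ES18}. Its analysis uses random unions of sets, which Brakensiek and Guruswami~\cite{BG25} brought to this subject from Gilmer's work~\cite{Gil22}. For unweighted set systems, Lovett, Meka and Wang~\cite{LMW26} give bounds in terms of non-redundancy. Those depend on $m$ and are incomparable with bounds in terms of chain length.

\subsubsection{Ultrasparsifiers}
Spectral sparsifiers of graphs that have few more edges than a spanning tree were introduced by Spielman and Teng~\cite{ST04} and improved in~\cite{KMST10,JS21}. Part 2 of Theorem~\ref{thm:main} is an analogue for set systems, where no quadratic form is available. Its proof goes through a one-sided statement without reweighting (Theorem~\ref{thm:prune}). Oveis Gharan and Sahami~\cite{OS25} studied such statements for binary linear codes, in the regime where about half of the coordinates are kept.

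\subsubsection{Additive approximations and lower bounds}
For \emph{additive} error, exponents below $2$ in bounded VC-dimension go back to Matou\v sek, Welzl and Wernisch~\cite{MWW93}. In Section~\ref{subsec:small} we follow Matou\v sek's method~\cite{Mat95} of chaining with Haussler's packing bound. The additional work is to get multiplicative error for all weights, with the right dependence on $k$. For this we use versions of the peeling and contraction arguments of~\cite{BGP26}, which descend from~\cite{Kar93,BK96,KPS24}. Our lower bound for small $\eps$ counts distinguishable weightings, as the sketching lower bounds for cuts do~\cite{ACKQWZ16,CKST19}, but with hyperplanes over a finite field in place of cuts.

\subsection*{Organization}

Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:game} introduces the contraction game and uses it to prune a set system. Section~\ref{sec:build} proves the upper bounds of Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves the lower bounds. Section~\ref{sec:conclusion} lists what remains open.

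\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Chain Length}

We write $\calU$ for the family of all unions of members of $\calS$, including $\emptyset$. For a vector $y$ and a set $A$ we write $y(A)=\sum_{x\in A}y(x)$. We let $\clip_M(s)$ be the point of $[-M,M]$ nearest to $s$. For $X\subseteq[m]$, put
\[
\free(X)=\bigcup\{S\in\calS: S\cap X=\emptyset\}.
\]
This is the largest member of $\calU$ that avoids $X$, and it shrinks as $X$ grows. Adding an atom $x$ to $X$ corresponds to a \emph{contraction} in the sense of~\cite{BGP26}: the sets that contain $x$ are discarded.

\begin{definition}
A sequence of atoms $x_1,\dots,x_\ell$ is \emph{triangular} if $x_i\in\free(\{x_1,\dots,x_{i-1}\})$ for every $i$. The \emph{chain length} $\CL(\calS)$ is the greatest length of a triangular sequence.
\end{definition}

This is the definition of~\cite{BGP26} with the order reversed. It also equals the greatest number of strict inclusions in a chain of $\calU$. Indeed, a triangular sequence gives the chain $\free(\emptyset)\supsetneq\free(\{x_1\})\supsetneq\cdots$. Conversely, a chain $U_0\supsetneq U_1\supsetneq\cdots$ gives a triangular sequence by choosing $x_i\in U_{i-1}\setminus U_i$.

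Subsequences of triangular sequences are triangular, and deleting atoms from the ground set does not increase the chain length. For a linear code, the codewords that witness a triangular sequence are linearly independent, so the chain length is at most the dimension.

\begin{claim}\label{clm:VC}
If $\CL(\calS)\le k$ and $k\ge1$, then the nonempty members of $\calS$ form a family of VC-dimension at most $k-1$.
\end{claim}

\begin{proof}
Suppose that they shatter $x_1,\dots,x_k$. This sequence is then triangular, and some nonempty member avoids all of it. Any atom of that member extends the sequence to length $k+1$.
\end{proof}

\subsection{Packing, Rademacher Averages and Partial Coloring}

\begin{theorem}[Haussler~\cite{Hau95}]\label{thm:haussler}
Let $\mu$ be a probability measure on a finite set, let $d\ge1$, and let $0<\gamma\le1$. A family of VC-dimension at most $d$ in which distinct members satisfy $\mu(S\triangle S')\ge\gamma$ has at most $(C/\gamma)^d$ members, where $C$ is an absolute constant.
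\end{theorem}

For a bounded set $\mathcal A\subseteq\R^n$, let $\Rad(\mathcal A)=\E_\sigma\sup_{f\in\mathcal A}\langle\sigma,f\rangle$, where $\sigma$ is uniform in $\{\pm1\}^n$. This quantity is subadditive under Minkowski sums and does not change on passing to the convex hull.

\begin{theorem}[see {\cite[Section~8.3]{Ver18}} and {\cite[Chapter~4]{LT91}}]\label{thm:rad}
\leavevmode
\begin{enumerate}
\item If $\mathcal A\subseteq\{0,1\}^n$ has VC-dimension at most $k$, where $k\ge1$, then $\Rad(\mathcal A)\le C_0\sqrt{kn}$ for an absolute constant $C_0$.
\item Applying an $L$-Lipschitz function to every coordinate of every member of $\mathcal A$ increases $\Rad(\mathcal A)$ by a factor of at most $L$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Lovett--Meka~\cite{LM15}]\label{thm:LM}
Let $v_1,\dots,v_M\in\R^n$ and $c_1,\dots,c_M\ge0$ satisfy $\sum_ie^{-c_i^2/16}\le n/16$. Then some $y\in[-1,1]^n$ has at least $n/2$ coordinates in $\{\pm1\}$ and satisfies $|\langle y,v_i\rangle|\le c_i\|v_i\|_2$ for all $i$.
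\end{theorem}

In~\cite{LM15} the coordinates come arbitrarily close to $\pm1$; the form above follows by compactness.

\section{Pruning via a Contraction Game}\label{sec:game}

The goal of this section is the following theorem. Note that it involves no reweighting.

\begin{theorem}\label{thm:prune}
Let $\calS\subseteq2^{[m]}$, $w:[m]\to\R_{>0}$ and $0<\delta\le1/2$. There is a set $T\subseteq[m]$ with $|T|\le\CL(\calS)+O(\delta m)$ such that
\[
w(S)\le\frac{15\ln(1/\delta)}{\delta}\,w(S\cap T)\qquad\text{for all }S\in\calS.
\]
\end{theorem}

We control $|T|$ through its \emph{excess} $\exc(T)$. This is the least number of atoms whose removal from $T$ leaves a set that can be ordered as a triangular sequence. Clearly $|T|\le\CL(\calS)+\exc(T)$, and adding one atom raises the excess by at most one. The next claim lets us add many atoms at a small cost.

\begin{claim}\label{clm:excess}
Suppose that $y_i\in\free\big((T\setminus D)\cup\{y_1,\dots,y_{i-1}\}\big)$ for $i=1,\dots,s$. Then $\exc(T\cup\{y_1,\dots,y_s\})\le\exc(T)+|D|$.
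\end{claim}

\begin{proof}
Take a longest triangular sequence in $T$, delete the atoms of $D$ from it, and append $y_1,\dots,y_s$. The result is triangular.
\end{proof}

\subsection{The Game}

Fix a block size $b\ge1$. A position consists of a set $X$ of contracted atoms and a pool $Q$. In each round the first player picks a block $A\subseteq Q\cap\free(X)$ of $b$ atoms, and the second player picks $x\in A$. The position then becomes $(X\cup\{x\},Q\setminus A)$. The \emph{depth} is the number of rounds that the first player can guarantee. Formally, $\dep_b(X,Q)=0$ if $|Q\cap\free(X)|<b$, and otherwise
\[
\dep_b(X,Q)=1+\max_{\substack{A\subseteq Q\cap\free(X)\\|A|=b}}\ \min_{x\in A}\ \dep_b(X\cup\{x\},Q\setminus A).
\]
By induction on $|Q|$, the depth cannot increase when $X$ grows or $Q$ shrinks. We use it as a potential, in the way that mistake bounds are used in online learning~\cite{Lit88}.

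\begin{claim}\label{clm:drop}
Let $A\subseteq Q$ have any size. Fewer than $b$ atoms $x\in A\cap\free(X)$ satisfy $\dep_b(X\cup\{x\},Q\setminus A)\ge\dep_b(X,Q)$.
\end{claim}

\begin{proof}
Otherwise let $A'$ consist of $b$ such atoms. Since $Q\setminus A'\supseteq Q\setminus A$, playing $A'$ shows that $\dep_b(X,Q)\ge1+\dep_b(X,Q)$.
\end{proof}

\subsection{Contraction Algorithm}

The next lemma extends $T$ so that no member of $\calU$ with a cheap trace on $T$ occupies most of a given pool. The family $\calD$ lists the cheap traces.

\begin{lemma}\label{lem:half}
Let $T_0,P\subseteq[m]$, $n=|P|$, $0<\delta\le1/2$ and $h\ge\max\{1,\delta n\}$. Let $\calD$ be a family of at most $e^h$ subsets of $[m]$, each of size at most $r$. There is a set $T'$ with $T_0\subseteq T'\subseteq T_0\cup P$ such that
\begin{enumerate}
\item $\exc(T')\le\exc(T_0)+384h+128\,r\ln(1/\delta)$, and
\item every $U\in\calU$ with $U\cap T'\in\calD$ satisfies $|(U\cap P)\setminus T'|\le n/2$.
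\end{enumerate}
\end{lemma}

\begin{proof}
If $n\le384h$, take $T'=T_0\cup P$. Otherwise let $L\ge1$ be the largest integer with $8^L\le n/(48h)$, and let $\rho=1/(128L)$. Note that $L\le\ln(1/\delta)$. We run Algorithm~\ref{alg:play}, breaking ties by a fixed rule. To \emph{process} a block $A\subseteq Q$ means to add a uniformly random atom of $A$ to $T$ and to remove all of $A$ from $Q$. Blocks of size $8^i$ are said to be at \emph{level} $i$.

\begin{algorithm}[ht]
\caption{Extend$(T_0,P,\calD)$}\label{alg:play}
$T\leftarrow T_0$ and $Q\leftarrow P$.\\
\For{$i=0,1,\dots,L-1$}{
\While{some $D\in\calD$ has $\dep_{8^i}(T\setminus D,Q)\ge\rho n/8^i$}{
Starting from $(T\setminus D,Q)$, follow an optimal strategy of the first player for $\lceil\rho n/8^i\rceil$ rounds. Process each block played, and use its random atom as the reply.\label{line:play}
}
}
While $|Q|\ge8^L$, process any block of $8^L$ atoms of $Q$.\label{line:last}\\
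\Return{$T'=T$.}
\end{algorithm}

\emph{The excess.} Each execution of line~\ref{line:play} removes at least $\rho n$ atoms from $Q$, so there are at most $128L$ executions. By Claim~\ref{clm:excess}, each raises the excess by at most $r$. Line~\ref{line:last} adds at most $n/8^L<384h$ atoms. This proves (1) for every outcome.

\emph{Progress at one level.} Fix $D\in\calD$ and a level $i\in\{1,\dots,L\}$, and let $b=8^{i-1}$. We follow the integer $\phi=\dep_b(T\setminus D,Q)$ during level $i$. It never increases, and it starts below $\rho n/b$ because the loop for level $i-1$ has ended. For a block $A$ at level $i$, let $g_D(A)$ be the number of atoms of $A$ whose selection would decrease $\phi$. With $T$ taken just before $A$ is processed, Claim~\ref{clm:drop} gives
\begin{equation}\label{eq:block}
\big|\big(A\cap\free(T\setminus D)\big)\setminus D\big|\le\frac{|A|}{8}+g_D(A).
\end{equation}
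Given the past, processing $A$ decreases $\phi$ with probability $p=g_D(A)/8^i$. Since $1-p+p/e\le e^{-p/2}$, the quantity
\[
\exp\Big(\sum_{A\text{ so far}}\frac{g_D(A)}{2\cdot8^i}-\#\{\text{decreases of }\phi\text{ so far}\}\Big)
\]
is a supermartingale during level $i$. There are at most $\rho n/b$ decreases. By Markov's inequality, except with probability $e^{-(h+L-i+1)}$,
\begin{equation}\label{eq:level}
\sum_{A\text{ at level }i}g_D(A)\le16\rho n+2\cdot8^i\,(h+L-i+1).
\end{equation}
Summed over all $D$ and $i$, these failure probabilities total at most $1/(e-1)<1$. Fix an outcome in which \eqref{eq:level} always holds.

\emph{Summing over levels.} Let $U\in\calU$ with $D=U\cap T'\in\calD$. Throughout the algorithm, $U\setminus T'\subseteq\free(T\setminus D)\setminus D$. The blocks at level $0$ lie inside $T'$, and fewer than $8^L$ atoms of $P$ lie in no block. The blocks are disjoint, so \eqref{eq:block} and \eqref{eq:level} give
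\[
|(U\cap P)\setminus T'|\le\frac n8+16L\rho n+2\cdot8^L\sum_{s\ge0}\frac{h+s+1}{8^s}+8^L
\le\frac n8+\frac n8+6\cdot8^Lh\le\frac n2.\qedhere
\]
\end{proof}

\subsection{From One Pool to All Weights}

\begin{proof}[Proof of Theorem~\ref{thm:prune}]
Let $K=\ln(1/\delta)/\delta$, so that $K>1$, and let $E_j=\{x:4^j\le w(x)<4^{j+1}\}$. We start with $T=\emptyset$ and treat the nonempty $E_j$ in order of decreasing $j$. For each $j$ we treat pools $E_j=P_{j,1}\supseteq P_{j,2}\supseteq\cdots$, each at most half as large as the previous one, until the pool is empty. While we treat $E_j$, the set $T$ lies in $E_{\ge j}=\bigcup_{i\ge j}E_i$.

\emph{Treating one pool.} Let $P=P_{j,\ell}$ and $n=|P|$. Give each atom $x\in E_i$ with $i\ge j$ the price
\[
a_{j,\ell}(x)=K\,2^{i-j}/\ell^2,
\]
and let $\calD=\{D\subseteq E_{\ge j}:a_{j,\ell}(D)\le n\}$. The members of $\calD$ have size at most $r=n\ell^2/K$. With $\lambda=\delta\ell^3$,
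\[
|\calD|\le\sum_{D\subseteq E_{\ge j}}e^{\lambda(n-a_{j,\ell}(D))}
\le\exp\Big(\delta\ell^3n+\sum_{i\ge j}|E_i|\,\delta^{\ell2^{i-j}}\Big).
\]
Let $h_{j,\ell}$ be twice the exponent on the right.

If $|\calD|\ge2$, then $h_{j,\ell}\ge2\ln2>1$, and we extend $T$ by Lemma~\ref{lem:half}. Otherwise $\calD=\{\emptyset\}$, and we add atoms of $P\cap\free(T)$ to $T$ one at a time until that set is empty. By Claim~\ref{clm:excess}, this does not raise the excess. In both cases the new set $T'$ satisfies conclusion (2) of Lemma~\ref{lem:half}, and the excess has grown by at most
\begin{equation}\label{eq:cost}
384\,h_{j,\ell}+128\,\delta\ell^2n.
\end{equation}

Now choose $U\in\calU$ to maximize $|U\cap P|-a_{j,\ell}(U\cap T')$. Comparison with $\emptyset$ shows that $U\cap T'\in\calD$. So the next pool $P_{j,\ell+1}=(U\cap P)\setminus T'$ has size at most $n/2$. For $S\in\calS$, comparison with $U\cup S$ shows that $|(S\cap P)\setminus U|\le a_{j,\ell}(S\cap T')$. Every atom that leaves the pool lies in $T'$ or outside $U$. Hence the final set $T$ satisfies
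\begin{equation}\label{eq:charge}
\big|(S\setminus T)\cap(P_{j,\ell}\setminus P_{j,\ell+1})\big|\le a_{j,\ell}(S\cap T\cap E_{\ge j}).
\end{equation}

\emph{Accuracy.} Multiply \eqref{eq:charge} by $4^{j+1}$ and sum over all pools. The left side is at least $w(S\setminus T)$. On the right side, an atom $x\in S\cap T\cap E_i$ contributes at most
\[
\sum_{j\le i}\sum_{\ell\ge1}4^{j+1}\,\frac{K2^{i-j}}{\ell^2}=\frac{4\pi^2}{3}K\,4^i\le14K\,w(x).
\]
Therefore $w(S)\le(1+14K)\,w(S\cap T)\le15K\,w(S\cap T)$.

\emph{Size.} We have $|P_{j,\ell}|\le2^{1-\ell}|E_j|$, so $\sum_{j,\ell}\ell^3|P_{j,\ell}|=O(m)$. Also $\ell2^s\ge\ell+s$, so $\sum_{\ell\ge1}\sum_{s\ge0}\delta^{\ell2^s}\le4\delta$. Thus the costs \eqref{eq:cost} sum to $O(\delta m)$, and $|T|\le\CL(\calS)+O(\delta m)$.
\end{proof}

\section{Building Sparsifiers}\label{sec:build}

Theorem~\ref{thm:prune} is useful once $m=O(k)$. We get there, and prove the upper bound in Part 1 of Theorem~\ref{thm:main}, by repeated partial coloring. In the first two subsections we assume that the ground set is $[n]$, that every atom has positive weight and lies in some member of $\calS$, and that $\CL(\calS)\le k$ with $k\ge2$. A vector $y\in[-1,1]^n$ has \emph{error} $\eta$ if
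\[
\Big|\sum_{x\in S}w(x)y(x)\Big|\le\eta\,w(S)\qquad\text{for all }S\in\calS.
\]

\subsection{A Basic Partial Coloring}

\begin{lemma}\label{lem:basic}
Some $y\in[-1,1]^n$ with at least $n/8$ coordinates in $\{\pm1\}$ has error $O(\sqrt{k/n})$.
\end{lemma}

\begin{proof}
\emph{Removing the weights.} Number the atoms so that $w(1)\ge\dots\ge w(n)$, put $w(n+1)=0$, and let $\calF=\{S\cap[j]:S\in\calS,\ j\le n\}$. Since
\[
\sum_{x\in S}w(x)y(x)=\sum_j\big(w(j)-w(j+1)\big)\,y(S\cap[j]),
\]
a vector $y$ has error $\eta$ as soon as $|y(F)|\le\eta|F|$ for all $F\in\calF$.

Let $\mathcal V$ be the family of unions of members of $\calF$, viewed as indicator vectors. Suppose that $\mathcal V$ shatters $x_1<\dots<x_s$. For each $i$, some $S\cap[j]\in\calF$ contains $x_i$ and none of the other $s-1$ atoms. Then $j\ge x_i$, so $S$ itself avoids $x_1,\dots,x_{i-1}$. The sequence is therefore triangular, and $s\le k$. By Theorem~\ref{thm:rad}, $\Rad(\mathcal V)\le C_0\sqrt{kn}$.

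\emph{Truncating the cone.} Let $\mathcal C$ be the cone of vectors $f=\sum_{F\in\calF}\lambda_F\one_F$ with all $\lambda_F\ge0$. Given such an $f$, select each $F$ independently with probability $1-e^{-\lambda_F}$. The union of the selected sets contains $x$ with probability $1-e^{-f(x)}$. So $1-e^{-f}$ lies in the convex hull of $\mathcal V$. The map $u\mapsto\min\{1,-\ln(1-u)\}$ is $e$-Lipschitz and sends $1-e^{-f}$ to $\min\{f,1\}$. By Theorem~\ref{thm:rad} and scaling, for every $M>0$,
\[
\Rad\big(\{\min\{f,M\}:f\in\mathcal C\}\big)\le eC_0M\sqrt{kn}.
\]
Put $\eta=64eC_0\sqrt{k/n}$ and $M=8/\eta$, and consider
\[
\mathcal H=\big\{\clip_1\big(\min\{f,M\}-\min\{f',M\}\big):f,f'\in\mathcal C\big\}.
\]
Then $\Rad(\mathcal H)\le2eC_0M\sqrt{kn}=n/4$. Fix $\sigma\in\{\pm1\}^n$ such that $\langle\sigma,g\rangle\le n/4$ for all $g\in\mathcal H$.

\emph{The linear program.} Let $y$ maximize $\langle\sigma,y\rangle$ subject to $y\in[-1,1]^n$ and $|y(F)|\le\eta|F|$ for all $F\in\calF$. By duality and complementary slackness, $\sigma=f-f'+z$, where $f,f'\in\mathcal C$, the vector $z$ is supported on $\{x:|y(x)|=1\}$, and
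\[
\eta\|f+f'\|_1+\|z\|_1=\langle\sigma,y\rangle\le n.
\]
So $f+f'$ exceeds $M$ on at most $n/8$ atoms. Suppose that fewer than $n/8$ coordinates of $y$ were $\pm1$. Then the member $g\in\mathcal H$ defined by $f$ and $f'$ would agree with $\sigma$ on more than $3n/4$ atoms. This would give $\langle\sigma,g\rangle>n/2$, contrary to the choice of $\sigma$.
\end{proof}

\subsection{A Better Partial Coloring for Large Ground Sets}\label{subsec:small}

\begin{lemma}\label{lem:better}
Let $d=k-1$. Some $y\in[-1,1]^n$ with at least $n/8$ coordinates in $\{\pm1\}$ has error $O\big(\sqrt{k/n}\cdot n^{-1/(2d)}\big)$.
\end{lemma}

We first split the atoms into classes. For $Z\subseteq U$ in $\calU$, let $\ell(Z,U)$ be the greatest number of strict inclusions in a chain of $\calU$ from $Z$ to $U$. Choose an integer $j_0$ with $2^{j_0}k<\min_xw(x)$, and let $Z_{j_0}=\emptyset$. For $j>j_0$, start from $Z=Z_{j-1}$. As long as some $U\in\calU$ with $U\supsetneq Z$ satisfies $w(U\setminus Z)\le2^j\ell(Z,U)$, replace $Z$ by $U$. Let $Z_j$ be the result, and let $G_j=Z_j\setminus Z_{j-1}$. The classes $G_j$ partition $[n]$, and at most $k$ of them are nonempty. By the stopping rule,
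\begin{equation}\label{eq:dense}
w(U\setminus Z_{j-1})\ge2^{j-1}\ell(Z_{j-1},U)\qquad\text{for all }U\in\calU\text{ with }U\supseteq Z_{j-1}.
\end{equation}
The chains used in the replacements concatenate to a single chain, so
\begin{equation}\label{eq:total}
\sum_jw(G_j)/2^j\le k.
\end{equation}
Call $x\in G_j$ \emph{light} if $w(x)\le2^{j+1}k/n$. By \eqref{eq:total}, at least $n/2$ atoms are light.

Suppose that $S\in\calS$ meets $G_j$. Applying \eqref{eq:dense} to $S\cup Z_{j-1}$ gives $w(S)\ge2^{j-1}$. Define
\[
\alpha(S,j)=\min\{k,\lceil w(S)/2^j\rceil\},\qquad
g_{S,j}(x)=\frac{k}{2^j\alpha(S,j)^2}\,w(x)\,\one[x\in S\cap G_j],
\]
where $g_{S,j}$ is a vector indexed by the light atoms. Let $\calG$ be the set of all these vectors. Since $\alpha(S,j)\le2w(S)/2^j$, summing two geometric series gives
\begin{equation}\label{eq:budget}
\sum_{j:\,S\cap G_j\ne\emptyset}\frac{2^j\alpha(S,j)^2}{k}\le\sum_{j\in\mathbb Z}\min\Big\{2^jk,\ \frac{4w(S)^2}{2^jk}\Big\}\le8\,w(S).
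\end{equation}
So it is enough to find a partial coloring of the light atoms that has small inner product with every vector in $\calG$. We call a set of vectors \emph{$\tau$-separated} if its pairwise Euclidean distances are at least $\tau$.

\begin{claim}\label{clm:packing}
There is an absolute constant $A\ge1$ such that for $0<\tau\le n^{-1/2}$, every $\tau$-separated subset of $\calG$ has at most $(A/(n\tau^2))^d$ members.
\end{claim}

\begin{proof}
Fix $j$ and $\alpha$. Let $\calP\subseteq\calS$ be a nonempty family of sets that meet $G_j$, have $\alpha(S,j)=\alpha$, and give distinct, $\tau$-separated vectors $g_{S,j}$. We first find $\calP'\subseteq\calP$ and $V\subseteq[n]$ such that
\begin{itemize}
\item $|\calP'|\ge2^{-k}|\calP|$ and $w(V)\le2\alpha2^j$,
\item $S\cap G_j\subseteq V$ for all $S\in\calP'$, and
\item the traces of $\calP'$ on $V$ have VC-dimension at most $\min\{4\alpha,d\}$.
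\end{itemize}
The bound $d$ always holds, by Claim~\ref{clm:VC}. If $\alpha=k$, take $\calP'=\calP$ and $V=G_j$, and use \eqref{eq:total}.

If $\alpha<k$, then every $S\in\calP$ has weight at most $\alpha2^j$. Let $Z=Z_{j-1}$, and start with $U=[n]$ and $\calP'=\calP$. While $w(U\setminus Z)>2\alpha2^j$, averaging shows that some $x\in U\setminus Z$ lies in at most half of the members of $\calP'$. Discard those members, and replace $U$ by the largest member of $\calU$ inside $U\setminus\{x\}$. The new $U$ still contains $Z$ and all remaining members of $\calP'$. There are at most $k$ such steps. At the end let $V=U\setminus Z$. By \eqref{eq:dense}, $\ell(Z,U)\le4\alpha$. If $\calP'$ shatters $s$ atoms of $V$, then adding to $Z$, one at a time, the sets that isolate these atoms gives a chain with $s$ strict inclusions below $U$. Hence $s\le4\alpha$, as required.

Let $\mu$ be the probability measure on $V$ proportional to $w$. For $S,S'\in\calP'$, the definition of lightness gives
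\[
\|g_{S,j}-g_{S',j}\|_2^2\le\frac{k^2}{4^j\alpha^4}\cdot\frac{2^{j+1}k}{n}\cdot w(V)\,\mu(S\triangle S')\le\frac4n\Big(\frac k\alpha\Big)^3\mu(S\triangle S').
\]
Theorem~\ref{thm:haussler}, with $\gamma=n\tau^2(\alpha/k)^3/4$, now yields
\[
|\calP|\le2^k\Big(\frac k\alpha\Big)^{12\alpha}\Big(\frac{4C}{n\tau^2}\Big)^d\le2^ke^{12k}\Big(\frac{4C}{n\tau^2}\Big)^d.
\]
There are at most $k^2$ pairs $(j,\alpha)$, and $k\le2d$. The claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:better}]
If $n<100A^d$, then $n^{-1/(2d)}=\Omega(1)$ and Lemma~\ref{lem:basic} suffices. Otherwise define $\tau_0\le n^{-1/2}$ by $(A/(n\tau_0^2))^d=n/100$, and let $\tau_i=2^{-i}\tau_0$. Let $\mathcal N_i$ be a maximal $\tau_i$-separated subset of $\calG$, stopping at an index where $\mathcal N_i=\calG$. By Claim~\ref{clm:packing}, $|\mathcal N_i|\le4^{id}n/100$. For $i\ge1$ and $g\in\mathcal N_i$, choose $\pi_i(g)\in\mathcal N_{i-1}$ within distance $\tau_{i-1}$ of $g$.

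We apply Theorem~\ref{thm:LM} on the light atoms. The vectors of $\mathcal N_0$ get threshold $0$, and the vectors $g-\pi_i(g)$ with $g\in\mathcal N_i$ get threshold $\sqrt{48id}$. The hypothesis holds because
\[
\frac n{100}\sum_{i\ge0}(4e^{-3})^{id}\le\frac n{32}.
\]
The resulting $y$ has at least $n/4$ coordinates in $\{\pm1\}$. By telescoping, every $g\in\calG$ satisfies
\[
|\langle y,g\rangle|\le\sum_{i\ge1}\sqrt{48id}\;\tau_{i-1}=O(\sqrt d\,\tau_0)=O\big(\sqrt{k/n}\cdot n^{-1/(2d)}\big).
\]
Extend $y$ by zero to the other atoms and apply \eqref{eq:budget}.
\end{proof}

\subsection{The Upper Bounds}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
\emph{Part 1.} If $k=1$, all nonempty members of $\calS$ coincide, and one atom suffices. Let $k\ge2$. Write the error in Lemma~\ref{lem:better} as $\eta(n)=C\sqrt k\,n^{-k/(2k-2)}$, and define $N$ by $\eta(N)=\eps/64$. Then $N=O(k\,\eps^{-2+2/k})$.

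Discard the atoms that lie in no set. While the current weights have support size $n>N$, restrict $\calS$ to that support and apply Lemma~\ref{lem:better}. After replacing $y$ by $-y$ if necessary, at least $n/16$ coordinates equal $-1$. Replace $w(x)$ by $w(x)(1+y(x))$. The support shrinks to at most $15n/16$, and the weight of each set changes by a factor in $1\pm\eta(n)$. Since $k/(2k-2)\ge1/2$, the errors of all rounds sum to at most $\eta(N)/(1-\sqrt{15/16})\le\eps/2$. So the weight of each set changes in total by a factor in $[1-\eps/2,e^{\eps/2}]\subseteq[1-\eps,1+\eps]$.

\emph{Part 2.} Part 1 with $\eps=1/2$ gives weights $w'$ of distortion $3$ on at most $C_1k$ atoms, for an absolute constant $C_1$. Let $\delta=45\ln\kappa/\kappa$. If $\delta>1/2$, then $w'$ already has the required size. Otherwise apply Theorem~\ref{thm:prune} to $w'$ on its support. We obtain a set $T$ of $k+O(\delta k)$ atoms. A suitable multiple of the restriction of $w'$ to $T$ has distortion $45\ln(1/\delta)/\delta\le\kappa$ with respect to $w$.

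\emph{Part 3.} Scan the support of $w'$ in order of nonincreasing weight, starting from $T=\emptyset$, and add $x$ to $T$ whenever $x\in\free(T)$. The added atoms form a triangular sequence, so $|T|\le k$. The first atom of any $S\in\calS$ to be scanned is added, since $T$ avoids $S$ at that time. Hence $w'(S\cap T)\ge w'(S)/(C_1k)$, and a multiple of the restriction of $w'$ to $T$ has distortion $3C_1k$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

The system of $k$ singletons shows that $\SP(k,\eps)\ge k$ for every $\eps<1$. This completes Part 3 of Theorem~\ref{thm:main}. We now prove the other two lower bounds.

\subsection{Large Distortion}

The following is a weighted form of the Hamming bound.

\begin{lemma}
Let $3\le\kappa\le k/9$. Give unit weight to each nonzero $v\in\F_2^k$, and consider the sets $S_a=\{v:\langle a,v\rangle=1\}$ for $a\in\F_2^k$. Every sparsifier of distortion $\kappa$ has at least $k+k\log_2\kappa/(18\kappa)$ atoms.
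\end{lemma}

\begin{proof}
Let $\widetilde w$ have $N$ atoms and total weight $W$. The sets $S_a$ with $a\ne0$ all have the same size, and their average weight under $\widetilde w$ is at least $W/2$. So each has weight at least $W/(2\kappa)$. In particular, their restrictions to $\supp(\widetilde w)$ are the nonzero words of a binary linear code of length $N$ and dimension $k$.

At least $N/2$ atoms of the support have weight at most $2W/N$. A nonzero codeword that uses only these atoms has at least $N/(4\kappa)$ ones. Let $s=\lfloor N/(9\kappa)\rfloor$. Since $N\ge k\ge9\kappa$, we have $s\ge k/(18\kappa)$. As $2s<N/(4\kappa)$, distinct $s$-subsets of these atoms lie in distinct cosets of the code. Therefore $2^{N-k}\ge(N/(2s))^s\ge\kappa^s$.
\end{proof}

\subsection{Small Error}

We build a family of weightings of a single linear code, such that two random members are distinguishable except with exponentially small probability. Small sparsifiers are too few to represent them all.

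Let $k\ge3$ and $d=k-1$, and let $q\ge2$ be a power of two. Split $\F_q$ into $q/2$ pairs $(b,b+1)$. For each pair and each $a\in\F_q^d$ with $a_1=1$, define
\[
f(v)=\one[\langle a,v\rangle=b]-\one[\langle a,v\rangle=b+1],\qquad v\in\F_q^d.
\]
Let $\calF$ be the set of these $R=q^d/2$ functions, and let $v$ be uniform in $\F_q^d$. Each $f\in\calF$ has mean zero and $\E f^2=2/q$. Functions with different $a$ are independent, and functions with the same $a$ have disjoint supports. So the members of $\calF$ are orthogonal, and the Gram matrix of the functions $f^2-2/q$ is at most $(2/q)I$. By Bessel's inequality, every complex function $g$ with $|g|\le1$ satisfies
\begin{equation}\label{eq:bessel}
\sum_{f\in\calF}|\E[gf]|^2\le\frac2q,\qquad\sum_{f\in\calF}\big|\E[g\,(f^2-2/q)]\big|^2\le\frac2q.
\end{equation}

Let $p\ge q$ be an integer such that $B=R/p$ is at least a large absolute constant $B_0$. Put $\theta=\sqrt{q/p}\le1$. For a uniformly random sequence $u=(f_1,\dots,f_p)$ of distinct members of $\calF$, let
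\[
z_u=\theta\,(f_1+\dots+f_p).
\]
By orthogonality, $\E_vz_u(v)^2=2$ for every $u$. The next claim says that $z_u$ is very unlikely to be close to a given function. The factor $\ln B$ in its exponent is the source of the factor $k$ in our bound.

\begin{claim}\label{clm:smallball}
For every fixed $z:\F_q^d\to\R$, we have $\E_v\cos(z_u(v)-z(v))\le0.6$ with probability at least $1-B^{-p/300}$ over $u$.
\end{claim}

\begin{proof}
Let $g_0=e^{-\mathrm iz}$ and $\tau=B^{1/4}\sqrt{2/(qR)}$, and reveal $f_1,\dots,f_p$ in order. Call step $j$ \emph{bad} if $|\E[g_{j-1}f_j]|$ or $|\E[g_{j-1}(f_j^2-2/q)]|$ exceeds $\tau$. Put $g_j=g_{j-1}$ after a bad step, and $g_j=g_{j-1}e^{\mathrm i\theta f_j}$ otherwise.

By \eqref{eq:bessel}, at most $2R/\sqrt B$ choices of $f_j$ are bad. So each step is bad with conditional probability at most $4/\sqrt B$. The probability of at least $p/100$ bad steps is then at most $2^p(4/\sqrt B)^{p/100}\le B^{-p/300}$. Assume that there are fewer.

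Since $f_j$ takes values in $\{0,\pm1\}$, we have $e^{\mathrm i\theta f_j}=1+\mathrm if_j\sin\theta-(1-\cos\theta)f_j^2$. Also $(2/q)(1-\cos\theta)\in[0.9/p,1/p]$. So a step that is not bad satisfies
\[
|\E g_j|\le(1-0.9/p)\,|\E g_{j-1}|+2\theta\tau.
\]
Hence $|\E g_p|\le e^{-0.89}+2\theta\tau p\le0.42+3B^{-1/4}$. By orthogonality, the terms of $z_u$ omitted at bad steps have a sum of $L_2$ norm at most $\sqrt{2/100}<0.15$. Therefore $|\E e^{\mathrm i(z_u-z)}|\le0.57+3B^{-1/4}\le0.6$.
\end{proof}

\begin{lemma}\label{lem:lower}
There is an absolute constant $\gamma>0$ with the following property. If $\eps\sqrt{pq}\le1/32000$, then some weighted linear code of dimension at most $k$ over $\F_q$ has no $(1\pm\eps)$ sparsifier of size at most $\gamma p\ln B$.
\end{lemma}

\begin{proof}
Let $n=\lceil p\ln B\rceil$, and draw $v_1,\dots,v_n\in\F_q^d$ independently and uniformly. Let $\calS$ consist of the supports of the words $(\langle a,v_x\rangle-b)_{x\in[n]}$, for $a\in\F_q^d$ and $b\in\F_q$. These words form a linear code of dimension at most $k$. Write $\bar z_u=(z_u(v_x))_{x\in[n]}$, and define the weights
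\[
w_u(x)=10+\clip_{10}(\bar z_u(x))\in[0,20].
\]
For independent $u$ and $u'$, put $\Gamma=\langle w_u-w_{u'},\,\bar z_u-\bar z_{u'}\rangle$.

\emph{$\Gamma$ is rarely small.} Suppose that $\E_v\cos(z_u-z_{u'})\le0.6$. Since $\cos(1/2)>0.87$, we have $|z_u(v)-z_{u'}(v)|\ge1/2$ with probability at least $0.14$ over $v$. Each of $|z_u(v)|$ and $|z_{u'}(v)|$ exceeds $10$ with probability at most $0.02$. So the $n$ terms of $\Gamma$, which are nonnegative and independent given $u$ and $u'$, are each at least $1/4$ with probability at least $0.1$. Claim~\ref{clm:smallball} and a Chernoff bound give
\begin{equation}\label{eq:rare}
\Pr[\Gamma<n/80]\le B^{-p/300}+e^{-n/80}\le3e^{-n/300}.
\end{equation}

\emph{Small sparsifiers make $\Gamma$ small too often.} Suppose that for every outcome of $v_1,\dots,v_n$ and every $u$ we can fix a $(1\pm\eps)$ sparsifier $\widetilde w_u$ of $w_u$ with at most $\gamma n$ atoms. Since $[n]\in\calS$, its total weight is at most $40n$. With $s=\lfloor\gamma n\rfloor$, the rounded vector $\lfloor\widetilde w_u\rfloor$ therefore takes at most
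\[
\binom ns\binom{40n+s}{s}\le e^{n/600}
\]
values, provided that $\gamma$ is small enough.

Call $u$ \emph{bounded} if $\|\bar z_u\|_2^2\le4n$. By Markov's inequality this has probability at least $1/2$ over $u$ and the points $v_x$. Apply Cauchy--Schwarz first over the rounded vectors and then over the points. It shows that, with probability at least $e^{-n/600}/4$, both $u$ and $u'$ are bounded and $\lfloor\widetilde w_u\rfloor=\lfloor\widetilde w_{u'}\rfloor$.

Consider this event. For $f\in\calF$, the vector $(f(v_x))_x$ is a difference of the indicators of two members of $\calS$, and each of these has weight at most $20n$. So each of the four inner products of $\widetilde w_u-w_u$ or $\widetilde w_{u'}-w_{u'}$ with $\bar z_u$ or $\bar z_{u'}$ has absolute value at most $\theta p\cdot40\eps n=40\eps\sqrt{pq}\,n$. Moreover, $\|\widetilde w_u-\widetilde w_{u'}\|_2\le\sqrt{2\gamma n}$, because the two vectors have the same rounding. For small enough $\gamma$ we conclude that
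\[
\Gamma\le160\,\eps\sqrt{pq}\,n+\sqrt{2\gamma n}\cdot4\sqrt n<n/80.
\]
Comparison with \eqref{eq:rare} gives $e^{n/600}\le12$. This is false when $B_0$ is large, since $n\ge\ln B_0$.
\end{proof}

\begin{proof}[Proof of the lower bound in Part 1 of Theorem~\ref{thm:main}]
The case $k=1$ is trivial. For $k=2$, let $n=\lceil1/\eps\rceil$ and take the sets $[n]\setminus\{x\}$ with unit weights. These are supports of words in a two-dimensional Reed--Solomon code. Suppose that a sparsifier $\widetilde w$ has $s<n$ atoms. Let $x$ be an omitted atom and $x'$ a heaviest one. Then
\[
\frac{(1-\eps)(n-1)}{s}\le\widetilde w(x')=\widetilde w([n]\setminus\{x\})-\widetilde w([n]\setminus\{x'\})\le2\eps(n-1),
\]
so $s\ge1/(4\eps)$.

Now let $k\ge3$ and $Y=(32000\,\eps)^{-2}$. If $Y<(2B_0)^6$, then $\eps=\Omega(1)$ and the bound $\SP(k,\eps)\ge k$ suffices. Otherwise let $q$ be the least power of two that is at least $B_0Y^{1/k}$, and let $p=\lfloor Y/q\rfloor$. Then $q\le2B_0Y^{1/k}\le\sqrt Y$, so $p\ge q$. Also $\eps\sqrt{pq}\le1/32000$ and
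\[
B=\frac{q^{k-1}}{2p}\ge\frac{q^k}{2Y}\ge\frac{B_0^k}{2}.
\]
Lemma~\ref{lem:lower} gives $\SP(k,\eps)=\Omega(kp)=\Omega(kY^{1-1/k})=\Omega(k\,\eps^{-2+2/k})$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem~\ref{thm:main} determines, up to absolute constants, the error that a given number of atoms can guarantee for set systems of a given chain length. We have not optimized the constants. In particular, when $k/9<\kappa<Ck$, we know the optimal size only up to an additive $O(\log k)$.

\textbf{Efficient pruning.} Algorithm~\ref{alg:play} evaluates the depth of a game for exponentially many starting positions. Can the set in Theorem~\ref{thm:prune} be found in time polynomial in $m$ and $|\calS|$?

\textbf{Particular families.} Our lower bounds use codes that are far from graphic. It would be interesting to know whether the factor $\log\kappa$ in Part 2 is needed for hypergraph cuts.

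\begin{thebibliography}{BKMT26}

\bibitem[ACK+16]{ACKQWZ16}
A.~Andoni, J.~Chen, R.~Krauthgamer, B.~Qin, D.~P. Woodruff and Q.~Zhang.
On sketching quadratic forms. In \emph{ITCS}, 2016.

\bibitem[BCK20]{BCK20}
C.~Bessiere, C.~Carbonnel and G.~Katsirelos.
Chain length and CSPs learnable with few queries. In \emph{AAAI}, 2020.

\bibitem[BG25]{BG25}
J.~Brakensiek and V.~Guruswami.
Redundancy is all you need. In \emph{STOC}, 2025. Full version: arXiv:2411.03451.

\bibitem[BGP26]{BGP26}
J.~Brakensiek, V.~Guruswami and A.~Putterman.
Multiplicative error set system sparsification: A simpler proof via chain length contraction. arXiv preprint, May 2026.

\bibitem[BK96]{BK96}
A.~A. Bencz\'ur and D.~R. Karger.
Approximating $s$-$t$ minimum cuts in $\widetilde O(n^2)$ time. In \emph{STOC}, 1996.

\bibitem[BKMT26]{BKMT26}
A.~Basu, P.~K. Kothari, R.~Meka and S.~Tudose.
Optimal sparsifiers for abelian Cayley graphs. arXiv:2607.08261, 2026.

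\bibitem[BSS09]{BSS}
J.~Batson, D.~A. Spielman and N.~Srivastava.
Twice-Ramanujan sparsifiers. In \emph{STOC}, 2009.

\bibitem[CKST19]{CKST19}
C.~Carlson, A.~Kolla, N.~Srivastava and L.~Trevisan.
Optimal lower bounds for sketching graph cuts. In \emph{SODA}, 2019.

\bibitem[ES18]{ES18}
R.~Eldan and M.~Singh.
Efficient algorithms for discrepancy minimization in convex sets. \emph{Random Structures \& Algorithms}, 53(2), 2018.

\bibitem[Gil22]{Gil22}
J.~Gilmer.
A constant lower bound for the union-closed sets conjecture. arXiv:2211.09055, 2022.

\bibitem[Hau95]{Hau95}
D.~Haussler.
Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension. \emph{J. Combin. Theory Ser. A}, 69(2), 1995.

\bibitem[JS21]{JS21}
A.~Jambulapati and A.~Sidford.
Ultrasparse ultrasparsifiers and faster Laplacian system solvers. In \emph{SODA}, 2021.

\bibitem[Kar93]{Kar93}
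D.~R. Karger.
Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm. In \emph{SODA}, 1993.

\bibitem[KMST10]{KMST10}
A.~Kolla, Y.~Makarychev, A.~Saberi and S.-H. Teng.
Subgraph sparsification and nearly optimal ultrasparsifiers. In \emph{STOC}, 2010.

\bibitem[KPS24]{KPS24}
S.~Khanna, A.~Putterman and M.~Sudan.
Code sparsification and its applications. In \emph{SODA}, 2024.

\bibitem[Lit88]{Lit88}
N.~Littlestone.
Learning quickly when irrelevant attributes abound: A new linear-threshold algorithm. \emph{Machine Learning}, 2, 1988.

\bibitem[LM15]{LM15}
S.~Lovett and R.~Meka.
Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.}, 44(5), 2015.

\bibitem[LMW26]{LMW26}
S.~Lovett, R.~Meka and Y.~Wang.
Moonflowers and efficient code sparsification. arXiv:2605.08676, 2026.

\bibitem[LT91]{LT91}
M.~Ledoux and M.~Talagrand.
\emph{Probability in Banach Spaces}. Springer, 1991.

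\bibitem[Mat95]{Mat95}
J.~Matou\v sek.
Tight upper bounds for the discrepancy of half-spaces. \emph{Discrete Comput. Geom.}, 13, 1995.

\bibitem[MWW93]{MWW93}
J.~Matou\v sek, E.~Welzl and L.~Wernisch.
Discrepancy and approximations for bounded VC-dimension. \emph{Combinatorica}, 13(4), 1993.

\bibitem[OS25]{OS25}
S.~Oveis Gharan and A.~Sahami.
Unweighted one-sided code sparsifiers and thin subgraphs. arXiv:2502.02799, 2025.

\bibitem[RR26]{RR26}
V.~Reis and T.~Rothvoss.
Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.

\bibitem[ST04]{ST04}
D.~A. Spielman and S.-H. Teng.
Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. In \emph{STOC}, 2004.

\bibitem[Ver18]{Ver18}
R.~Vershynin.
\emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
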